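\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\mot}{\mathrm{MOT}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Otil}{\tilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Approximate Sparse Linear Programming in Truly-Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an additive approximation scheme for linear programs that inspects only an $n^{-\Omega(1)}$ fraction of the program. The input has $n$ variables in $[0,1]$, a constant number of variables per constraint, and $m$ nonzero coefficients. Allowing violation $\gamma$ and a $\gamma$ fraction of outlier variables, we estimate the optimum within $\pm\gamma n$ in time $O((n+m)/n^{\delta(\gamma)})$. Coefficients may have either sign, and a variable may occur in any number of constraints.
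\begin{itemize}
\item The truly subquadratic estimation of Earth Mover's Distance, due to Beretta and Rubinstein, is a special case with two variables per constraint. Our result shows that it needs no matching or flow structure.
\item For every $k$, the value of $k$-marginal optimal transport with an arbitrary cost tensor can be estimated within $\pm\gamma$ in time $O(n^{k-\delta(\gamma)})$, and we show that the exponent must tend to $k$ as $\gamma\to0$. For $k\ge3$ the previous bounds were $\Omega(n^{k-1})$ and $\Otil(n^k)$.
\end{itemize}
\end{abstract}

\section{Introduction}

Beretta and Rubinstein \cite{BR24} showed that the Earth Mover's Distance (EMD) between two distributions on $n$ points can be estimated within $\pm\gamma$ in time $n^{2-\Omega_\gamma(1)}$, for arbitrary costs in $[0,1]$. EMD is the value of a linear program with $2n$ variables and $n^2$ constraints, so they approximate a linear program while leaving almost all of it unread. Their algorithm, like the matching algorithm of Bhattacharya, Kiss and Saranurak \cite{BKS23} on which it builds, works with augmenting paths. It is natural to ask how far the phenomenon extends beyond matchings.

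We show that it extends to every linear program with few variables per constraint. A \emph{$k$-sparse program} has the form
\begin{equation}\label{eq:lp}
\opt=\min\big\{\ip cy \;\big|\; y\in[0,1]^n,\ \ip{g_j}{y}\ge h_j\text{ for all }j\big\},
\end{equation}
where $c,g_j\in[-1,1]^n$ and each $g_j$ has between $1$ and $k$ nonzero entries. The support of $g_j$ is the \emph{scope} of the constraint. Each variable has a list of the constraints in which it occurs, and $m$ is the total length of the lists. The algorithm knows $n$ and $m$. In one query it can read an entry of $c$, the length of a list, or one constraint from a list.

As in \cite{BR24}, we allow a few outliers. A point $y\in[0,1]^n$ is \emph{$\gamma$-feasible} if there is a set of at most $\gamma n$ variables such that $\ip{g_j}y\ge h_j-\gamma$ whenever the scope of $g_j$ avoids that set. Let $\opt_\gamma\le\opt$ be the minimum of $\ip cy$ over $\gamma$-feasible points. A minimum over the empty set is $\infty$.

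\begin{theorem}[Main Theorem]\label{thm:main}
For all constants $k\ge1$ and $0<\gamma\le1/4$ there are a constant $\delta=2^{-O_k(\gamma^{-4}\log(1/\gamma))}$ and an algorithm that, given a $k$-sparse program, runs in time $O((n+m)/n^{\delta})$ and with high probability outputs $\hat T$ such that
\[
\opt_\gamma-\gamma n\le\hat T\le\opt+\gamma n .
\]
If $\hat T<\infty$, it also returns a data structure for a $\gamma$-feasible point $y$ with $\ip cy\le\hat T+\gamma n$. The data structure computes any coordinate of $y$ in time $O((1+m/n)\,n^{\gamma})$.
\end{theorem}

The program need not be a packing or covering program, and we assume nothing about how the scopes overlap.

\paragraph{Outliers and convexity are needed.}
Consider minimizing $\sum_v y_v$ subject to $y_v\ge y_1$ for all $v>1$ and to many copies of $y_1\ge0$. Changing one copy to $y_1\ge1$ raises the optimum from $0$ to at least $(1-2\gamma)n$, even if violation $\gamma$ is allowed. So without outliers $\Omega(m)$ queries are necessary. The theorem also fails for integer programs, since approximating minimum vertex cover within a factor below $7/6$ takes $\Omega(n)$ queries in bounded-degree graphs \cite{BOT02,PR07}.

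\paragraph{Multimarginal optimal transport.}
For distributions $\mu_1,\dots,\mu_k$ and a cost function $d$ on $k$-tuples of points, let
\[
\mot(\mu_1,\dots,\mu_k)=\min\big\{\E_{u\sim\zeta}[d(u)]\;\big|\;\zeta\text{ has marginals }\mu_1,\dots,\mu_k\big\}.
\]
For $k=2$ this is EMD. For $k\ge3$ it includes Wasserstein barycenters, and it is no longer a flow problem \cite{LHCJ22}. Here outliers cost little, and we obtain a purely additive estimate together with a matching lower bound.

\begin{theorem}[Multimarginal transport]\label{thm:mot}
Fix $k\ge2$. Suppose that we can sample from $\mu_1,\dots,\mu_k$, each supported on at most $n$ points, and can query a cost function $d$ with values in $[0,1]$.
\begin{enumerate}
\item[(a)] For every $\gamma>0$ there is $\delta>0$ such that $\mot$ can be estimated within $\pm\gamma$, with high probability, from $O(n)$ samples in time $O(n^{k-\delta})$.
\item[(b)] For every $\delta>0$ there is $\gamma>0$ such that estimating $\mot$ within $\pm\gamma$ with probability $2/3$ takes $\Omega(n^{k-\delta})$ queries to $d$.
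\end{enumerate}
\end{theorem}

Part (b) is a short reduction from the lower bound for $k=2$ of Azarmehr, Behnezhad, Roghani and Rubinstein \cite{ABRR25}.

\paragraph{Matchings in hypergraphs.}
Part (a) comes from the following form of the main theorem. A \emph{fractional matching} of a hypergraph gives nonnegative values to the edges, with total at most $1$ at each vertex.

\begin{theorem}[Main theorem, hypergraph interpretation]\label{thm:hyper}
For all constants $k$ and $\gamma>0$ there are $\delta>0$ and an algorithm with the following guarantees. Its input is a hypergraph on $n$ vertices, with edges of size at most $k$ and weights in $[0,1]$, given by incidence lists of total length $m$. In time $O((n+m)/n^\delta)$ it estimates the maximum weight $\nu^*$ of a fractional matching within $\pm\gamma n$, with high probability. It also returns a data structure for a fractional matching of weight at least $\nu^*-\gamma n$, which reports the nonzero values at any vertex in time $O((1+m/n)\,n^\gamma)$.
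\end{theorem}

Our exponent $\delta$ is very small, and we do not determine its best possible dependence on $\gamma$.

\subsection{Related Work}

\paragraph{Matching and EMD.}
In the adjacency-matrix model, Behnezhad \cite{Beh21} estimates the size of a maximum matching within a factor $2$ and an additive $\gamma n$ in time $\Otil(n)$. The algorithm of \cite{BKS23} removes the factor $2$ in time $n^{2-\Omega_\gamma(1)}$, and \cite{BR24} extends it to costs. The exponent must approach $2$ both with adjacency lists \cite{BRR24} and with the adjacency matrix \cite{ABRR25}. These works all concern graphs, and they are the closest to ours.

\paragraph{Multimarginal transport.}
Lin, Ho, Cuturi and Jordan \cite{LHCJ22} gave an $\Otil(n^k/\gamma^2)$ time algorithm, which Augustino et al.\ \cite{ASA26} recently improved to $\Otil(n^k/\gamma)$. The latter paper proves that writing down a near-optimal coupling takes $\tilde\Omega(n^k)$ queries. For estimating the value it proves a lower bound of $\Omega(n^k/(1+\gamma n))$, which at constant accuracy is a factor $n$ below the upper bound. Theorem~\ref{thm:mot} improves both sides of this gap.

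\paragraph{Sublinear algorithms for linear programs.}
The solvers of \cite{GK95,CHW12} are sublinear when the constraint matrix is dense, but they spend at least constant time on each constraint. For a $k$-sparse program that is already linear time. If every variable occurs in few constraints, then local algorithms estimate the optimum of packing and covering programs \cite{KMW16,PR07} and of basic relaxations of constraint satisfaction problems \cite{Yos11}. Their cost grows quickly with the maximum degree $\Delta$. Even for bipartite matching it is $\Delta^{\Theta(1/\gamma)}$ for small $\Delta$; see Cohen and Roghani \cite{CR26}.

\paragraph{Techniques.}
We take from \cite{BKS23,BR24} the plan of representing each iterate by an oracle and paying a constant factor in the exponent per iteration. Our outer loop is Polyak's switching subgradient method \cite{Pol67}. Estimating the loads of a growing fractional matching from a vertex sample comes from round compression \cite{CLM18,GGK18}. Our test for saturated vertices adapts the level tests of Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos \cite{KMNT20}; recursion with constant branching is also central to \cite{CR26}. Our listing lemma extends a degree-pruning step of \cite{BKS23} by means of the sunflower argument of Erd\H os and Rado \cite{ER60}.

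\section{Technical Overview}

\paragraph{From linear programs to hypergraph matchings.}
Suppose that the current point $y$ is not $\gamma$-feasible. Then $\Omega(n)$ constraints with disjoint scopes are each violated by more than $\gamma$. Moving toward all of them at once reduces the squared distance to every feasible point by $\Omega(n)$. So a constant number of moves suffices, and the whole task is to find a large matching of violated scopes.

We cannot write $y$ down. We only have an oracle that computes one coordinate by reading $Q$ lists, where $Q$ is a small power of $n$. Hence we can learn fewer than $n/Q$ coordinates, and for most constraints we never know whether they are violated. Our main technical result, Theorem~\ref{thm:large}, nevertheless builds an oracle for a large matching that reads $Q^{O(1)}$ lists per query.

\paragraph{Why hypergraphs are harder.}
In a graph, a vertex of high degree has neighbors in a small random sample, so its load can be estimated from the sample alone. In a hypergraph, all the edges at $u$ may also contain one partner $u'$, which the sample misses. For example, each edge may be the union of two pairs from a hidden sparse graph, with the pairs joined to each other densely. We must then resolve conflicts between overlapping pairs, which requires local exploration, and match the pairs to each other, which requires global sampling. Each task depends on the outcome of the other.

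\paragraph{A template algorithm.}
We keep a bounded-degree family of \emph{links}, which splits each edge into connected \emph{blocks}. We grow a fractional matching, capping the load on every union of two or more blocks at a tiny value. These caps make sampling accurate. A single block has an \emph{allowance} instead, which doubles when it is used up. A vertex \emph{dies} when the allowances of its blocks add up to about $1$.

At the end, every edge contains a dead vertex or a union of blocks that reached its cap. If many vertices die, the fractional matching is large. Otherwise we add the capped unions as new links. This lowers the number of blocks in many disjoint edges, so it can happen fewer than $k$ times.

\paragraph{Implementing the template.}
Allowances start at $Q^{-O(1)}$, so there are only $O(\log Q)$ doubling phases. A randomized death test gives a recursion with constant branching per phase, so a death time costs $Q^{O(1)}$. Everything else about a tuple of vertices can be computed from their death times and from tables built on the samples. This lets us recognize a new link when we see one, but we still have to find the new links at a given vertex. A listing lemma does this for any sparse family that can be recognized in this way.

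\paragraph{Paper organization.}
Section~\ref{sec:prelim} sets up the oracle model. Section~\ref{sec:template} analyzes the template, and Section~\ref{sec:impl} implements it. Section~\ref{sec:main} derives Theorems~\ref{thm:main}--\ref{thm:hyper}.

\section{Preliminaries}\label{sec:prelim}

The parameters $k,\alpha,\gamma$ are constants, and $n$ is sufficiently large in terms of them. The notation $\Otil$ hides such constants and polylogarithmic factors. We write ``whp'' for probability $1-n^{-\omega(1)}$. Arithmetic operations and uniform draws from $[0,1]$ take unit time. A random value attached to an object is drawn when first needed and is then stored in a dictionary, so all answers of an oracle are consistent.

Throughout, $Q=n^{\Omega(1)}$ is a parameter. The exponent in $Q^{O(1)}$ \emph{depends only on $k$}, and $Q$ is small enough that every quantity written this way is at most $\sqrt n$. A \emph{$\rho$-sample} contains each vertex independently with probability $\rho$. We always have $1/\rho=Q^{O(1)}$, so whp a $\rho$-sample has at most $2\rho n$ vertices. A procedure that draws a larger one aborts.

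\begin{definition}[Labelled hypergraph]
Let $V$ be a set of $n$ vertices and $\Sigma$ a set of $\mathrm{polylog}(n)$ labels. A \emph{labelled set} is a set of distinct vertices with one label for each. A \emph{labelled hypergraph} $\cH$ is a family of labelled sets of a common size $r\le k$. A \emph{candidate} is a nonempty subset of a member of $\cH$.

Given $\lambda:V\to\Sigma$, a labelled vertex, set or tuple is \emph{true} if its labels agree with $\lambda$. We identify a true set with its set of vertices. The true members of $\cH$ are the \emph{edges} of an ordinary hypergraph $H$.
\end{definition}

We access $\cH$ by \emph{scans}. A scan of $v$ lists all members of $\cH$ that contain $v$, under any labels, in time $\Otil(W)$ for a parameter $W\ge1$. It therefore also reveals all candidates that contain $v$.

\begin{definition}[Oracles and rules]
An oracle has \emph{cost} $Q$ if it answers each query in worst-case time $\Otil(QW)$. A \emph{matching oracle} returns the matched edge at a given vertex, if there is one. A \emph{rule} is a procedure that takes a candidate and runs in polylogarithmic time. It may use stored tables and random values, but it does not query $\lambda$.
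\end{definition}

To \emph{refine} the labels by a function $\lambda'$, we replace $\lambda$ by $(\lambda,\lambda')$ and each member of $\cH$ by all its extensions to the new labels. This leaves $H$ unchanged and keeps existing rules valid. We refine a constant number of times, each time by a function with $O(\log n)$ values, so scans still take time $\Otil(W)$.

The next two sections prove the following theorem. Its counterpart for graphs is the large-matching oracle of \cite{BKS23}.

\begin{theorem}[Large matchings]\label{thm:large}
For every $k$ there is a constant $C$, and for every $0<\alpha\le1$ there is $\beta=\Omega_k(\alpha^2/\log(2/\alpha))$, such that the following holds. Suppose that $\lambda$ has an oracle of cost $Q$, where $n^{\Omega(1)}\le Q\le n^{1/(2C)}$. In time $\Otil(nW/Q)$ we can build an oracle of cost $Q^C$ for a matching of $H$. If $H$ has a matching of size at least $\alpha n$, then whp our matching has size at least $\beta n$.
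\end{theorem}

For Theorem~\ref{thm:mot}(b) we use the following lower bound. Its hard instances are bipartite, which is how \cite{ABRR25} applies it to EMD.

\begin{theorem}[Theorem 1 of \cite{ABRR25}]\label{thm:abrr}
For every $\delta>0$ there is $\varepsilon>0$ such that estimating the maximum matching size of a bipartite graph with $n$ vertices per side within $\pm\varepsilon n$, with probability $2/3$, takes $\Omega(n^{2-\delta})$ adjacency-matrix queries.
\end{theorem}

\section{A Template Algorithm}\label{sec:template}

In this section we ignore running time. We are given an $r$-uniform hypergraph $H$ on $V$ and a family $\Gamma$ of subsets of $V$, called \emph{links}.

The \emph{components} of a set $\sigma\subseteq V$ are the connected components of the hypergraph on $\sigma$ formed by the links contained in $\sigma$. A \emph{face} of an edge $e$ is a nonempty union of components of $e$. The components of a face are exactly the components of $e$ that it contains.

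We are also given a family of sets with one component, called \emph{blocks}. It includes every component of every edge, and each vertex lies in at most $b$ blocks. The \emph{root} of a block is its smallest vertex. Finally, we are given a rate $\rho$. Both $b$ and $1/\rho$ are $Q^{O(1)}$.

\paragraph{Loads and their estimates.}
For edge weights $x$, the \emph{load} of a set $\sigma$ is $X(\sigma)=\sum_e x_e$, summed over the edges $e$ that have $\sigma$ as a face. If $\sigma$ is an edge, its estimate is $\hat X(\sigma)=x_\sigma=X(\sigma)$. If $|\sigma|<r$, then for a $\rho$-sample $S$ we let
\begin{equation}\label{eq:Z}
Z_S(\sigma)=\sum_{e:\ \sigma\text{ is a face of }e}x_e\prod_{B}\frac{\one[\mathrm{root}(B)\in S]}{\rho},
\end{equation}
where $B$ ranges over the components of $e$ outside $\sigma$. The estimate $\hat X(\sigma)$ is the median of $Z_S(\sigma)$ over $\lceil\log n\rceil$ independent samples. Each step of the algorithm draws fresh samples and uses them for all faces.

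\begin{algorithm}[ht]
Set $\kappa_1=1/(bQ)$ and $\kappa_{j+1}=\kappa_j\rho^k/(bQ)$. Set $P=k\lceil\log_2(1/\kappa_1)\rceil$ and $w=\kappa_k/n^k$, and let $L$ be the least integer with $2^Lw>10$.

Start with $x_e=0$ for every edge and with \emph{allowance} $a(B)=\kappa_1$ for every block. Write $a_t(B)$ for the allowance after phase $t$. For a face $\sigma$, let $\capa(\sigma)=a(\sigma)$ if $\sigma$ has one component, and $\capa(\sigma)=\kappa_j$ if it has $j\ge2$ components.

For every block $B$ and $v\in B$ draw an independent uniform $\theta_{v,B}\in[0,1]$, and put
\[
N_v(s,j)=|\{B\ni v:\ \theta_{v,B}\le2^j a_s(B)\}|.
\]
\emph{Death test at time $t$:} a living vertex $v$ dies if $N_v(s,t-s)\ge4^{t-s}$ for some $0\le s\le t$.

\smallskip
Apply the death test at time $0$. Then, for each phase $t=1,\dots,P$:
\begin{enumerate}
\item Unfreeze all faces. For each step $i=0,\dots,L$:
\begin{itemize}
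\item freeze, for the rest of the phase, every face with $\hat X(\sigma)\ge\capa(\sigma)$;
\item add $2^iw$ to $x_e$ for every edge $e$ that has no dead vertex and no frozen face.
\end{itemize}
\item Double the allowance of every frozen block that has no dead vertex.
\item Apply the death test at time $t$.
\end{enumerate}
\caption{Template Algorithm.}\label{alg:template}
\end{algorithm}

\paragraph{Analysis.}
Both $P$ and $L$ are $O(\log n)$. Let $\tau_v\in\{0,\dots,P,\infty\}$ be the time at which $v$ dies. Call a face \emph{full} if it has at least two components and is frozen in some phase. At the end of the run, put $A_v=\sum_{B\ni v}a(B)$ and $\ell_v=\sum_{e\ni v}x_e$.

\begin{lemma}\label{lem:loads}
Whp, throughout the run every face satisfies $X(\sigma)\le5\capa(\sigma)$, and every estimate satisfies $|\hat X(\sigma)-X(\sigma)|\le\capa(\sigma)/2$.
\end{lemma}
\begin{proof}
We use induction over the steps, noting that caps never decrease. Suppose that the load bound holds before some step, and condition on the run so far.

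Let $\sigma$ be a face with $|\sigma|<r$ and $j$ components. Then $\E[Z_S(\sigma)]=X(\sigma)$. The terms of \eqref{eq:Z} for $e$ and $e'$ are independent unless they involve a common root, and in that case their covariance is at most $\rho^{-k}x_ex_{e'}$. Fix $e$. For every such $e'$, one of the at most $kb$ blocks $B$ that share a root with a component of $e$ is a component of $e'$ outside $\sigma$. Then $\sigma\cup B$ is a face of $e'$ with $j+1$ components, so its load is at most $5\kappa_{j+1}$. Since $\kappa_j\le\capa(\sigma)$,
\[
\Var[Z_S(\sigma)]\le\rho^{-k}X(\sigma)\cdot5kb\,\kappa_{j+1}=\frac{5k}{Q}X(\sigma)\,\kappa_j\le\frac{25k}{Q}\capa(\sigma)^2 .
\]
By Chebyshev's inequality, one sample errs by more than $\capa(\sigma)/2$ with probability at most $100k/Q$. The median therefore errs with probability $n^{-\omega(1)}$, and we take a union bound over the faces.

A face that gains load in this step is not frozen, so it has $X(\sigma)<\frac32\capa(\sigma)$. If $i=0$, it gains at most $n^kw\le\capa(\sigma)$. If $i>0$, every edge that grows also grew in step $i-1$, by half as much, so the face gains at most $2X(\sigma)$. In both cases the load bound is preserved.
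\end{proof}

On the event of Lemma~\ref{lem:loads}, a frozen face has load at least half its current cap. Hence a block whose allowance was ever doubled ends with $X(B)\ge a(B)/4$. Each edge at $v$ has exactly one component that contains $v$, so $\ell_v=\sum_{B\ni v}X(B)$. This gives
\begin{equation}\label{eq:Al}
A_v\le1/Q+4\ell_v\qquad\text{and}\qquad\ell_v\le5A_v .
\end{equation}

\begin{lemma}\label{lem:stopped}
On the event of Lemma~\ref{lem:loads}, every edge ends with $x_e<10$, and it contains a dead vertex or has a full face.
\end{lemma}
\begin{proof}
If $a_t(B)\ge1$, then $N_v(t,0)\ge1$ for all $v\in B$, so these vertices are dead by time $t$. Thus all caps stay below $2$, and $x_e=X(e)<10$. In particular, no edge grows in step $L$ of any phase.

Suppose that $e$ ends with no dead vertex and no full face. Then in every phase some component of $e$ is frozen and has its allowance doubled. Some component is doubled at least $P/k$ times. Its allowance reaches $1$, so its vertices die, a contradiction.
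\end{proof}

The next lemma says that the death test acts like a constant threshold on $A_v$.

\begin{lemma}\label{lem:death}
For every vertex $v$, we have $\Pr[A_v>z]\le e^{-z/2}$ for all $z\ge1$, and $\Pr[v\text{ dies and }A_v\le z]\le2z$ for all $z>0$.
\end{lemma}
\begin{proof}
Fix all random choices except the values $\theta_{v,B}$ of this vertex. These values affect the run only through $\tau_v$. Consider the virtual run in which $v$ is exempt from the death test. It does not depend on the $\theta_{v,B}$, and it has the same allowances as the real run up to and including time $\tau_v$.

Let $\hat A_s$ be the total allowance at $v$ after phase $s$ of the virtual run, and define $\hat N(s,j)$ like $N_v(s,j)$ from the virtual allowances. We have $\hat A_0\le1/Q$ and $\hat A_s\le\hat A_{s+1}\le2\hat A_s$. The real allowances at $v$ stop changing when $v$ dies, so $A_v=\hat A_{\min(\tau_v,P)}$.

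For the first bound, let $s$ be the first time with $\hat A_s>z/2$; if there is none, the event is empty. Then $\hat A_s\le z$. So $A_v>z$ implies $\tau_v>s$, and hence $\hat N(s,0)=0$. This has probability at most $e^{-\hat A_s}\le e^{-z/2}$.

For the second bound, let $s$ be the last time with $\hat A_s\le z$; again, if there is none, the event is empty. If $v$ dies with $A_v\le z$, then $\tau_v\le s$. Since $\hat N$ is nondecreasing in its first argument, $\hat N(s,j)\ge4^j$ for some $j\ge0$. We have $\E[\hat N(s,j)]\le2^jz$, so Markov's inequality bounds the probability by $\sum_{j\ge0}2^{-j}z=2z$.
\end{proof}

To \emph{round $x$ at rate $p$}, select each edge independently with probability $\min(1,px_e)$. A selected edge is \emph{isolated} if it meets no other selected edge.

\begin{lemma}\label{lem:dichotomy}
For $0<\alpha\le1$ there are constants $p\le1$ and $\beta_\alpha=\Omega_k(\alpha^2/\log(2/\alpha))$ with the following property. Let $M$ be a matching of $H$ with $|M|\ge\alpha n$. With probability at least $1-1/(3k)$, the run has $\sum_ex_e\le n\log n$, has at most $nQ/\kappa_k$ full faces, and satisfies one of the following:
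\begin{enumerate}
\item[(i)] at least $3\alpha n/4$ edges of $M$ have a full face;
\item[(ii)] rounding $x$ at rate $p$ gives at least $\beta_\alpha n$ isolated edges with probability at least $\beta_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $z=\alpha/(160k)$ and $\eta=\alpha z/(80k)$. Choose $Y=O_k(\log(2/\alpha))$ such that $Y\ge1$ and $(Y+2)e^{-Y/2}\le\eta/(50k)$. Lemma~\ref{lem:death} gives $\E[A_v]\le3$ and $\E[A_v\one[A_v>Y]]\le(Y+2)e^{-Y/2}$. By these bounds, the second part of that lemma and Markov's inequality, the three statements
\[
\sum_vA_v\le\frac{n\log n}5,\qquad
\sum_{v:\,A_v>Y}A_v\le\frac{\eta n}5,\qquad
|\{v\text{ dead}:A_v\le z\}|\le\frac{\alpha n}8
\]
fail with probability at most $o(1)$, $1/(10k)$ and $1/(10k)$ respectively. Assume that they hold, together with the event of Lemma~\ref{lem:loads}.

By \eqref{eq:Al}, $\sum_ex_e\le n\log n$. Each full face has load at least $\kappa_k/2$, and each edge has at most $2^k$ faces. So there are at most $2^{k+1}n\log n/\kappa_k\le nQ/\kappa_k$ full faces.

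Suppose that (i) fails. By Lemma~\ref{lem:stopped}, at least $\alpha n/4$ vertices are dead, so at least $\alpha n/8$ vertices have $A_v>z$. By \eqref{eq:Al} each of these has $\ell_v\ge z/5$, and therefore $\sum_ex_e\ge\alpha zn/(40k)=2\eta n$. Call an edge \emph{good} if all its vertices have $A_v\le Y$. By \eqref{eq:Al} the other edges weigh at most $\eta n$ in total, so the good edges weigh at least $\eta n$.

Let $p=1/(10kY)$, so that $px_e\le1$. The edges that meet a good edge $e$ weigh at most $5kY$ in total. Hence $e$ is selected and isolated with probability at least $px_e/2$. The number of isolated edges has expectation at least $p\eta n/2$ and never exceeds $n$. This gives (ii) with $\beta_\alpha=p\eta/4$.
\end{proof}

\section{Implementing the Template in Sublinear Time}\label{sec:impl}

We now return to the setting of Section~\ref{sec:prelim}, where $H$ consists of the true members of $\cH$.

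\subsection{From Rules to Listing Oracles}

A scan may return a huge number of candidates, of which very few are true. The following lemma finds most of the true ones with few label queries.

\begin{lemma}[Listing]\label{lem:list}
Suppose that $\lambda$ has an oracle of cost $Q$, and let $\cG$ be a family of candidates recognized by a rule. In time $\Otil(nW/Q)$ we can build a rule for a subfamily $\cG^\circ\subseteq\cG$ and an oracle of cost $Q^{O(1)}$ with the following behavior. There is a set $F\subseteq V$ such that, given $v\in F$, the oracle reports failure. Given $v\notin F$, it lists all true members of $\cG^\circ$ that contain $v$, and there are at most $Q^{O(1)}$ of them.

Suppose moreover that $\cG$ has at most $nQ$ true members, and let $M$ be a fixed collection of pairwise disjoint true members. Then with probability $1-o(1)$, all but $o(n)$ members of $M$ belong to $\cG^\circ$ and avoid $F$.
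\end{lemma}
\begin{proof}
We treat each size separately and take unions at the end. So assume that all members of $\cG$ have size $s$.

\emph{Construction.} Let $\cG_s$ consist of all orderings of all members of $\cG$, and let $D_s=k!\,Q$. A \emph{pattern} of length $j$ is a $j$-tuple of labelled vertices in which a nonempty subset of the first $j-1$ entries is replaced by wildcards. For $j=s,s-1,\dots,2$, set
\[
\rho_j=\frac1{QD_j},\qquad q_j=\lceil Q\rho_j^{-k}\rceil,\qquad D_{j-1}=|\Sigma|\,(k^2q_j)^k,
\]
and do the following.
\begin{itemize}
\item Draw a $\rho_j$-sample $S_j$ and query the labels of its vertices.
\item \emph{Record} every pattern that is matched by some tuple of $\cG_j$ whose entries at the wildcards are true and lie in $S_j$.
\item Let $\cG_j'$ consist of the tuples of $\cG_j$ that match no recorded pattern, and let $\cG_{j-1}$ consist of their prefixes of length $j-1$.
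\end{itemize}
Let $\cG^\circ$ consist of the members of $\cG$ for which no prefix of any ordering matches a recorded pattern. With the recorded patterns in a dictionary, this is a rule.

The tuples of $\cG_j$ and $\cG_j'$ that contain a given vertex can be computed from one scan of that vertex and the patterns recorded so far. So scanning the vertices of $S_j$ finds all the patterns to be recorded. Since $\rho_j\le Q^{-2}$, the construction takes time $\Otil(nW/Q)$.

\emph{The oracle.} Given $v$, scan it and start from the tuple whose only entry is $v$ with its true label. From a true tuple of length $j-1$, go through its extensions in $\cG'_j$, query the label of each new vertex, and continue from the extensions that are true. If more than $QD_1$ extensions are examined in total, report failure; this defines $F$. Otherwise, output the members of $\cG^\circ$ that were reached. Every true member of $\cG^\circ$ containing $v$ has an ordering that starts with $v$, so it is reached. The cost is $Q^{O(1)}$.

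\emph{Few tuples are examined.} We claim that whp, for every $j$,
\begin{equation}\label{eq:few}
\text{at most $nD_{j-1}$ tuples of $\cG'_j$ have their first $j-1$ entries true.}
\end{equation}
Condition on $\cG_j$, which does not depend on $S_j$. A \emph{filling} of a pattern is a tuple of $\cG_j$ that matches it and is true at the wildcards. The vertices at the wildcards form the \emph{petal} of the filling. If a pattern has $q_j$ pairwise disjoint petals, it is recorded except with probability $(1-\rho_j^k)^{q_j}\le e^{-Q}$. So whp all such patterns are recorded.

We now show by induction on $i$ that a pattern with $i$ wildcards has at most $(k^2q_j)^i$ fillings in $\cG_j'$. The base case is a tuple with no wildcards, which is matched only by itself. If a pattern has a filling in $\cG'_j$, then it is not recorded. A maximal family of disjoint petals therefore covers fewer than $kq_j$ vertices, and every petal contains one of them. There are at most $k^2q_j$ ways to choose such a vertex and its position, and each choice leaves $i-1$ wildcards. This completes the induction. Applying the bound to the $n|\Sigma|$ patterns that fix only the last entry proves \eqref{eq:few}.

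Each tuple counted in \eqref{eq:few} is examined only in the search from its first vertex, and no other tuple is examined. Since $D_1$ is the largest of the $D_j$, we get $|F|\le kn/Q$.

\emph{Few members of $M$ are lost.} By the hypothesis on $\cG$ and by \eqref{eq:few}, whp each $\cG_j$ has at most $nD_j$ true tuples. Suppose that a prefix $f$ of an ordering of some $\sigma\in M$ matches a pattern that was recorded because of $f'\in\cG_j$. Then $f'$ is true at the wildcards and agrees with $f$ elsewhere. So $f'$ is true, contains a vertex of $S_j$, and has its last vertex in $\sigma$. As the members of $M$ are disjoint, each $f'$ accounts for at most one of them. The expected number of true tuples of $\cG_j$ that meet $S_j$ is $O(\rho_jnD_j)=O(n/Q)$. Markov's inequality and the bound on $|F|$ finish the proof.
\end{proof}

\subsection{Implementing One Run of the Template}

Call a family $\Gamma$ of links \emph{$Q$-accessible} if it satisfies three conditions: it is the set of true members of a family recognized by a rule, each vertex lies in at most $Q$ links, and an oracle of cost $Q$ lists the links at a given vertex.

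\begin{lemma}\label{lem:run}
Suppose that $\lambda$ has an oracle of cost $Q$ and that $\Gamma$ is $Q$-accessible. There is a choice of the blocks and of $b,1/\rho=Q^{O(1)}$ for which, in time $\Otil(nW/Q)$, we can build the following description of a run of Algorithm~\ref{alg:template}:
\begin{itemize}
\item an oracle of cost $Q^{O(1)}$ for the death times $\tau_v$;
\item after refining the labels by $\tau$, a rule that tells whether a true candidate is a full face, and returns its final weight if it is an edge.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Blocks.} We take as blocks the true candidates that have one component. Every vertex of a block containing $v$ is reached from $v$ through at most $k-1$ links, and at most $(kQ)^k$ vertices can be reached in this way. So we can take $b=(kQ)^{k^2}$. The blocks at $v$, with their labels, can be listed at cost $Q^{O(1)}$, using one scan of $v$ to check which sets are candidates.

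\emph{Tables and replay.} The \emph{status} of $v$ at time $t$ is $\tau_v$ if $\tau_v\le t$, and $\infty$ otherwise. It determines the statuses of $v$ at earlier times. A \emph{key} for phase $t$ is a candidate together with a guessed status at time $t-1$ for each of its vertices. A key is true if its labels and statuses are all correct. For each sample $S$ drawn in phase $t$ we store a table, indexed by keys of size less than $r$, in which missing entries are $0$. The invariant is that the entry at every true key $\sigma$ equals $Z_S(\sigma)$.

Given a key $\sigma$ and the tables so far, we can \emph{replay} the algorithm on the at most $2^k$ subsets of $\sigma$. Components come from the rule for $\Gamma$, and deaths come from the guessed statuses. The estimates for sets of size less than $r$ come from the tables. If $|\sigma|=r$, we also maintain $x_\sigma$, which is its own estimate. These data determine the frozen faces and the allowances at every step. A replay takes polylogarithmic time. On a true key it reproduces the real allowances, frozen faces and weight, by induction over the steps. Once all the tables are built, replay is the rule that the lemma asks for.

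\emph{Computing a status.} Suppose that the tables of phases $1,\dots,t$ are built. To find the status of $v$ at time $t$, first find its status at time $t-1$, if $t>0$. If $v$ is still alive, list its blocks and consider the sets
\[
\mathcal C_s=\{B\ni v:\ \theta_{v,B}\le2^{t-s}a_s(B)\},\qquad s=0,\dots,t .
\]
Since allowances at most double in a phase, $\mathcal C_{s+1}\subseteq\mathcal C_s$. The set $\mathcal C_0$ is computed directly. We go through $s=0,\dots,t$, and report that $v$ dies at time $t$ as soon as $|\mathcal C_s|\ge4^{t-s}$. Otherwise, if $s<t$, we obtain $\mathcal C_{s+1}$ by computing $a_{s+1}(B)$ for each of the fewer than $4^{t-s}$ blocks $B\in\mathcal C_s$. For this we recursively find the statuses at time $s$ of the vertices of $B$, and then replay.

The total number $R_t$ of calls satisfies $R_0=1$ and
\[
R_t\le1+R_{t-1}+k\sum_{s<t}4^{t-s}R_s .
\]
By induction $R_t\le(12k)^t$, because the three terms are at most $1/12$, $1/12$ and $1/2$ times $(12k)^t$. As $P=O_k(\log Q)$, we get $R_P=Q^{O(1)}$. Hence there is $Q'=Q^{O(1)}$, not depending on $\rho$, such that at cost $Q'$ we can list the blocks at a vertex together with the labels and statuses of all their vertices. We set $\rho=1/(QQ')$.

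\emph{Building a table.} We build the tables in the order of the steps. Let $S$ be a sample of phase $t$. For each $u\in S$ we list the blocks with root $u$, together with their true labels and their statuses at time $t-1$. This needs only the tables of earlier phases. Call the resulting true keys the \emph{sampled blocks}.

Next we scan the vertices of $S$. We consider each distinct member of $\cH$ that is found, with every guess of statuses. For each resulting key $e$ we compute the current weight $x_e$ by replay. For each proper face $\sigma$ of $e$ whose $j\ge1$ remaining components are all sampled blocks, we add $\rho^{-j}x_e$ to the entry at $\sigma$. If $\sigma$ is a true key, then the contributing keys $e$ are true, and they are exactly the edges for which the product in \eqref{eq:Z} is nonzero. So the invariant holds.

A table takes time $\Otil(|S|\,Q'W)=\Otil(nW/Q)$, and there are $O(\log^3n)$ tables.
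\end{proof}

\subsection{Finding a Large Matching}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
An \emph{attempt} consists of $r$ stages. Stage $i$ starts with a label oracle of cost $Q_i$ and a $Q_i$-accessible family $\Gamma_i$. We take $Q_1=Q$ and $\Gamma_1=\emptyset$, and put $\alpha_i=2^{1-i}\alpha$. The stage runs the template by Lemma~\ref{lem:run} and refines the labels by $\tau$. It then applies Lemma~\ref{lem:list} twice, with a parameter $Q_i^{O(1)}$ that exceeds both $Q_i/\kappa_k$ and the cost of the refined labels.

The first application is to the edges selected by rounding $x$ at the rate that Lemma~\ref{lem:dichotomy} gives for $\alpha_i$. This family has a rule, which compares the weight with a stored random value. The \emph{output} of the stage consists of the true members $e$ of $\cG^\circ$ such that the listing oracle returns exactly $\{e\}$ at every vertex of $e$. This is always a matching of $H$, and it has an oracle of cost $Q_i^{O(1)}$. It includes every isolated edge that lies in $\cG^\circ$ and avoids $F$.

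The second application is to the full faces. We refine the labels by membership in its failure set $F$. We then form $\Gamma_{i+1}$ by adding to $\Gamma_i$ the true members of its family $\cG^\circ$ that avoid $F$. For some $Q_{i+1}=Q_i^{O(1)}$, the new labels have cost $Q_{i+1}$ and $\Gamma_{i+1}$ is $Q_{i+1}$-accessible. So an attempt takes time $\Otil(nW/Q)$, and all its oracles have cost $Q^{O(1)}$.

Call stage $i$ \emph{promising} if $H$ has a matching $M_i$ of size at least $\alpha_in$ in which every edge has at most $r-i+1$ components with respect to $\Gamma_i$. If $H$ has a matching of size $\alpha n$, then stage $1$ is promising. In a promising stage, apply Lemma~\ref{lem:dichotomy} to $M_i$.

If (i) holds, choose one full face in each of $3\alpha_in/4$ edges of $M_i$. These faces are disjoint. By Lemma~\ref{lem:list}, with probability $1-o(1)$ all but $o(n)$ of them become links. Each such link merges at least two components of its edge, so stage $i+1$ is promising. In stage $r$, case (i) is impossible, because an edge with one component has no full face. Hence with probability at least $1-r/(3k)-o(1)\ge1/2$, some stage satisfies the conclusion of Lemma~\ref{lem:dichotomy} with case (ii).

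Consider the first such stage, and let $\beta'=\min_i\beta_{\alpha_i}$. With probability at least $\beta'$, its rounding has at least $\beta'n$ isolated edges. With probability $1-o(1)$, it selects at most $nQ$ edges and Lemma~\ref{lem:list} keeps all but $o(n)$ of the isolated ones. So with probability at least $\beta'/3$, some output of the attempt has size at least $\beta'n/2$.

We make $\lceil\log^2n\rceil$ independent attempts, where an aborted attempt outputs the empty matching. We estimate the size of every output within $\pm o(n)$ from $\mathrm{polylog}(n)$ random vertices, and return the one with the largest estimate. Whp its size is at least $\beta n$, where $\beta=\beta'/4$. Finally, we choose $C$ larger than all the exponents that occur.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $W=1+m/(\gamma n)$. At most $\gamma n$ variables have lists longer than $W$. We declare them outliers and ignore every constraint that contains one of them. In particular, we never read their lists.

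Let $\Sigma$ be the set of multiples of $1/\lceil\log n\rceil$ in $[0,1]$. The current point $y\in\Sigma^n$ plays the role of $\lambda$. For $r\le k$, let $\cH_r$ consist of the labelled scopes of size $r$ on which the labels violate some constraint with that scope by more than $\gamma$. A scan reads one list and tries all labels, so it takes time $\Otil(W)$. Let $\alpha=\gamma/k^2$, and take $C$ and $\beta\le1$ from Theorem~\ref{thm:large}.

\paragraph{Testing a threshold.}
Given a threshold $T$, start from $y=0$ and perform at most $R=\lceil6k/(\beta\gamma^2)\rceil$ rounds. Each round does the following.
\begin{enumerate}
\item Estimate $\ip cy$ within $\pm\gamma n$ by sampling. If the estimate exceeds $T+2\gamma n$, replace $y$ by $y-\gamma c$. This is an \emph{objective round}.
\item Otherwise, apply Theorem~\ref{thm:large} to each $\cH_r$, and estimate the size of each matching within $\pm\beta n/4$. If all estimates are below $3\beta n/4$, \emph{accept}. If not, take the matching with the largest estimate. For each of its scopes, \emph{use} the lexicographically first constraint $(g,h)$ with that scope that is violated by more than $\gamma$, by adding $(\gamma/k)g$ to $y$.
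\end{enumerate}
After each round, move every coordinate to the nearest point of $\Sigma$. If no round accepts, \emph{reject}.

\paragraph{Running time.}
A coordinate of the new point can be computed from $O(1)$ queries to the old point, one query to the matching, and one list. So after $i$ rounds $y$ has an oracle of cost $Q_i$, where $Q_0=n^{2\delta}$ and $Q_{i+1}=Q_i^{C+1}$. We take $\delta=\gamma(C+1)^{-R-1}/4$. Then $Q_R=n^{\gamma/(2C+2)}$, so Theorem~\ref{thm:large} applies in every round. The total time is $\Otil(nW/n^{2\delta})=O((n+m)/n^\delta)$, and every oracle answers in time $O(Wn^\gamma)$. Since $R=O_k(\gamma^{-4}\log(1/\gamma))$, the exponent $\delta$ has the stated form.

\paragraph{Correctness.}
Whp all the estimates and all the calls to Theorem~\ref{thm:large} succeed, and we assume this from now on.

\begin{lemma}\label{lem:test}
If the test accepts, then $\ip cy\le T+3\gamma n$, and there is a set of at most $2\gamma n$ variables such that every constraint avoiding it is violated by at most $\gamma$. If the test rejects after $R_0$ objective rounds, then
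\begin{equation}\label{eq:cert}
R_0\big(\ip cz-T\big)+\frac1k\sum_{(g,h)\text{ used}}\big(h-\ip gz\big)>0\qquad\text{for all }z\in[0,1]^n,
\end{equation}
where a constraint is counted once for each use.
\end{lemma}
\begin{proof}
Suppose that the test accepts. The bound on $\ip cy$ follows from step 1. All the matchings found have size below $\beta n$, so for each $r$ a maximal matching of violated scopes of size $r$ has fewer than $\alpha n$ members. Together these maximal matchings cover at most $k^2\alpha n=\gamma n$ variables. We add these variables to the outliers.

Suppose that the test rejects, and fix $z$. Moving the coordinates to $\Sigma$ increases $\|y-z\|^2$ by at most $o(n)$. In an objective round we have $\ip cy>T+\gamma n$, so $\|y-z\|^2$ changes by at most
\[
-2\gamma\ip c{y-z}+\gamma^2n+o(n)\le2\gamma\big(\ip cz-T\big)-\gamma^2n+o(n).
\]
Any other round uses at least $\beta n/2$ constraints with disjoint scopes. Each of them has $\ip gy<h-\gamma$ and $\|g\|^2\le k$, so it changes $\|y-z\|^2$ by at most
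\[
\frac{2\gamma}k\ip g{y-z}+\frac{\gamma^2}k\le\frac{2\gamma}k\big(h-\ip gz\big)-\frac{\gamma^2}k .
\]
Let $\Lambda$ be the left side of \eqref{eq:cert}. The total change over the $R$ rounds is at most
\[
2\gamma\Lambda-R\cdot\frac{\beta\gamma^2n}{2k}+o(n)\le2\gamma\Lambda-3n+o(n).
\]
It is also at least $-n$. Hence $\Lambda>0$.
\end{proof}

We test every multiple of $\gamma n$ in $[-2n,2n]$. Let $\hat T$ be the smallest accepted threshold, or $\infty$ if there is none. A threshold $T\ge\opt$ cannot be rejected, since an optimal $z$ would violate \eqref{eq:cert}. So $\hat T\le\opt+\gamma n$. If $\hat T<\infty$, then the accepted point is $2\gamma$-feasible and has $\ip cy\le\hat T+3\gamma n$. Running the algorithm with $\gamma/3$ in place of $\gamma$ proves Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:hyper}}

We may assume $\gamma\le1/4$. Let $w_e$ be the edge weights. By duality, $\nu^*$ is the minimum of $\sum_vy_v$ over $y\in[0,1]^n$ subject to $\sum_{v\in e}y_v\ge w_e$ for all edges $e$. Run the threshold tests above on this program, so that $\hat T\le\nu^*+\gamma n$. The accepted point becomes feasible if we set the outliers to $1$ and replace every other $y_v$ by $\min(1,y_v+\gamma)$. This costs at most $3\gamma n$, so $\hat T\ge\nu^*-6\gamma n$.

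To obtain a fractional matching, consider the rejected threshold $T=\hat T-\gamma n$. Taking $z$ to be the all-ones vector in \eqref{eq:cert} shows that $R_0\ge1$. Let $x_e$ be the number of uses of $e$ divided by $kR_0$, and let $\ell_v=\sum_{e\ni v}x_e$. Taking $z_v=\one[\ell_v>1]$ in \eqref{eq:cert} gives
\[
\sum_ew_ex_e-\sum_v\max(\ell_v-1,0)>T .
\]
Divide each $x_e$ by $\max(1,\max_{v\in e}\ell_v)$. The result is a fractional matching. The weight lost is at most $\sum_{v:\ell_v>1}\ell_v(1-1/\ell_v)=\sum_v\max(\ell_v-1,0)$, so its weight exceeds $T\ge\nu^*-7\gamma n$. Its values at a vertex are computed from a constant number of lists and of queries to the oracles of the $R$ rounds. Replacing $\gamma$ by $\gamma/7$ finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:mot}}

\begin{proof}[Proof of part (a)]
Draw $N=\lceil k^2n/\gamma^2\rceil$ samples from each $\mu_i$, and let $\hat\mu_i$ be their empirical distribution. The total variation distance between $\mu_i$ and $\hat\mu_i$ has expectation at most $\frac12\sqrt{n/N}$. By McDiarmid's inequality it is at most $\gamma/k$ whp. Changing one marginal changes $\mot$ by at most the total variation distance, since we can compose a coupling with a maximal coupling of the old and new marginals. So passing to the empirical distributions costs at most $\gamma$.

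Form the complete $k$-partite hypergraph on the $kN$ samples, with weights $w_e=1-d(e)$. We claim that
\begin{equation}\label{eq:motnu}
\nu^*=N\big(1-\mot(\hat\mu_1,\dots,\hat\mu_k)\big).
\end{equation}
Couplings, multiplied by $N$, are exactly the fractional matchings that saturate every vertex. Any fractional matching leaves the same total deficit in each part. It can therefore be completed to a saturating one by adding the normalized product of its deficit vectors, and this does not lower its weight (see also \cite{ASA26}). This proves \eqref{eq:motnu}.

Each entry of an incidence list is obtained with one query to $d$, and the lists have total length $kN^k$. Theorem~\ref{thm:hyper} with accuracy $\gamma/k$ thus estimates $\mot$ within $\pm2\gamma$ in time $O(n^{k-\delta})$. It remains to halve $\gamma$.
\end{proof}

\begin{proof}[Proof of part (b)]
Given $\delta$, take $\varepsilon\le1$ from Theorem~\ref{thm:abrr} and put $\gamma=\varepsilon^2/(500k)$. Let $G$ be a bipartite graph with $n$ vertices per side and maximum matching size $\nu$. Let $N=\lceil200kn/\varepsilon\rceil$, and take the uniform distributions on sets $U_1,\dots,U_k$ of size $N$, where $U_1$ and $U_2$ contain the two sides of $G$. For each pair $(u,v)\in U_1\times U_2$ choose an independent uniform \emph{secret} $s(u,v)\in U_3\times\dots\times U_k$. Give cost $0$ to the tuple $(u,v,s(u,v))$ whenever $uv$ is an edge of $G$, and cost $1$ to all other tuples.

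By \eqref{eq:motnu}, $N(1-\mot)$ is the fractional matching number of the tuples of cost $0$. It is at most $\nu$, because a fractional matching of these tuples projects to one of the bipartite graph $G$. Conversely, fix a maximum matching of $G$. In expectation, at most $kn^2/N\le\varepsilon n/200$ of its edges share a secret coordinate with another of its edges. So $N(1-\mot)\ge\nu-\varepsilon n/2$ with probability at least $0.99$. Since $\gamma N\le\varepsilon n/2$, an estimate of $\mot$ within $\pm\gamma$ then gives $\nu$ within $\pm\varepsilon n$.

Suppose that an algorithm produces such an estimate with $q$ queries. After a constant number of repetitions, we may assume that it succeeds with probability $0.9$. To simulate it, we need to query $G$ at $(u,v)$ only when it first guesses $s(u,v)$. Let $K=N^{k-2}$. Until a secret is guessed, it is uniform among the values not yet tried for its pair. So a query to a pair with fewer than $K/2$ tried values makes a first correct guess with probability at most $2/K$. Also, at most $2q/K$ pairs ever reach $K/2$ tried values. The expected number of queries to $G$ is therefore at most $4q/K$.

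If we stop the simulation after $400q/K$ queries to $G$, it still succeeds with probability above $2/3$. Theorem~\ref{thm:abrr} now gives $q=\Omega(Kn^{2-\delta})=\Omega(N^{k-\delta})$.
\end{proof}

\end{document}
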